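\documentclass[12pt,leqno]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\z}{\zeta}
\newcommand{\kap}{\operatorname{cap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large\bf ASYMPTOTICS of CHEBYSHEV POLYNOMIALS\\ without SMOOTHNESS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Szeg\H{o}--Widom asymptotics are established for the Chebyshev polynomials, and for their norms, on every regular Parreau--Widom set in the complex plane for which the Direct Cauchy Theorem holds. In particular, they hold on an arbitrary finite system of continua. Roughness of the boundary enters the formulas through a bounded, slowly varying weight which equals one outside a set of zero length. If the equilibrium measure is absolutely continuous with respect to length, this weight disappears, and strong asymptotics are also obtained for the orthogonal polynomials of every measure in the Szeg\H{o} class.
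\end{abstract}

\section{Introduction and Main Results}

Let $K\subset\C$ be a compact set whose complement $\Om:=\overline\C\setminus K$ is connected and regular for the Dirichlet problem. Given a positive continuous function $w$ on $K$, let $T_{n,w}$ be the monic polynomial of degree $n$ with the least uniform norm $\|wT_{n,w}\|_K$, and let $T_n:=T_{n,1}$. We study these polynomials and their norms as $n\to\infty$.

Faber \cite{fab} found the asymptotics for an analytic Jordan curve, and Widom \cite{wid} for a finite system of smooth Jordan curves. On the real line, where the alternation theorem is available, the theory was extended to finitely many intervals in \cite{csz}, and to Parreau--Widom sets with the Direct Cauchy Theorem by Christiansen, Simon, Yuditskii, and Zinchenko \cite{csyz}. Nonreal arcs do not behave as Widom expected (see \cite{totyud}). The case of one analytic arc was settled only recently by Buchecker, Eichinger, Rubin, and Wennman \cite{berw}, who leave systems of arcs and curves open.

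For rough sets the literature offers estimates rather than asymptotics. The ratio $\|T_n\|_K/\kap(K)^n$ is bounded for quasismooth and for quasiconformal components \cite{and16,and17,andnaz}. For an arbitrary finite system of continua, the bound $O(\log n)$ is stated by Andrievskii \cite{and16}, and boundedness is posed as a problem in \cite[Open Problem 3.1]{cszrev}. We show that asymptotic formulas hold with no assumption on the shape of the boundary.

Let $g$ be the Green function of $\Om$ with pole at infinity, extended by zero to $K$, and let $\mu$ be the equilibrium measure of $K$. Set
$$
\Phi:=\exp(g+i\tilde g),\qquad \ga(z):=\frac{\Phi'(z)}{\Phi(z)}=\int\frac{d\mu(t)}{z-t},
$$
where $\Phi(z)\sim z/\kap(K)$ at infinity. A multiple-valued function in $\Om$ with single-valued modulus and a distinguished branch at infinity is called \emph{multiplicative}. Its multipliers along closed curves form its \emph{character}. Let $\chi$ be the character of $1/\Phi$, and let $H^\infty(\al)$ consist of the bounded multiplicative analytic functions with character $\al$.

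Let $z_j$ be the zeros of $\ga$ in $\Om\setminus\{\infty\}$, repeated according to multiplicity, and let $G(z):=\sum_jg_\Om(z,z_j)$. The \emph{Parreau--Widom condition} is
\begin{equation}\label{pw}
G(\infty)=\sum_jg(z_j)<\infty .
\end{equation}
The gradient lines of $g$ issuing from infinity (Green lines) are labelled by $\theta=\arg\Phi\in\T:=\R/2\pi\Z$. We put $dm:=d\theta/2\pi$. Under (\ref{pw}) almost every line ends at a point $\la(\theta)\in\partial K$. The limit of a function $F$ along the line is denoted by $F^*(\theta)$. The \emph{Direct Cauchy Theorem} is the property that
\begin{equation}\label{dct}
h(\infty)=\int h^*dm
\end{equation}
for every meromorphic function $h$ in $\Om$ such that $|h|e^{-G}$ has a harmonic majorant.

We call $K$ \emph{admissible} if (\ref{pw}) and (\ref{dct}) hold. Admissibility depends only on the conformal type of $\Om$ (see \cite{has}). Every finite union of nondegenerate continua with connected complement is admissible. So is every homogeneous subset of $\R$ (see \cite{csyz}), and hence every set whose complement is conformally equivalent to the complement of such a subset.

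By Lemma \ref{lem1} below, we can discard a null set of Green lines so that every point is the end of at most two lines and the ends of any null set of lines form a $\mu$-null set. Let $\sum_z$ denote the sum over the remaining $\theta$ with $\la(\theta)=z$. For a Borel function $\rho$ on $K$ lying between two positive constants, let
\begin{equation}\label{ext}
\begin{gathered}
\|F\|_\rho:=\mu\mbox{-}\operatorname*{ess\,sup}_{z\in K}\ \rho(z)\sum\nolimits_z|F^*(\theta)|,\\
M(\rho,\al):=\min\{\|F\|_\rho:\ F\in H^\infty(\al),\ F(\infty)=1\}.
\end{gathered}
\end{equation}
For a system of smooth curves this is Widom's extremal problem, and for an analytic arc it is the problem of \cite{berw}.

\begin{theorem}\label{th1}
Let $K$ be admissible. There exist a set $S\subset\partial K$ of zero length and Borel functions $\ka_n$ on $K$, depending only on $K$, such that
\begin{equation}\label{kap}
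1\le\ka_n\le c_0,\qquad \ka_n=1\ \mbox{ on }K\setminus S,\qquad
\log\frac{\ka_{n+1}}{\ka_n}\to0\ \mbox{ weak$^*$ in }L^\infty(\mu),
\end{equation}
where $c_0$ is an absolute constant, and such that for every positive continuous $w$,
\begin{gather}
\|wT_{n,w}\|_K=(1+o(1))\,M(w\ka_n,\chi^n)\kap(K)^n,\label{norm}\\
\frac{T_{n,w}}{\kap(K)^n\Phi^n}-F_n\to0\quad\mbox{locally uniformly in }\Om.\label{strong}
\end{gather}
Here $F_n$ is any extremal function for $M(w\ka_n,\chi^n)$. In particular, if $\mu$ is absolutely continuous with respect to length, then (\ref{norm}) and (\ref{strong}) hold with $\ka_n\equiv1$.
\end{theorem}

The last assumption is satisfied whenever $\partial K$ lies on countably many rectifiable curves (see Section 2). Thus Theorem \ref{th1} gives explicit asymptotics for all finite systems of rectifiable arcs, curves, and trees, and it extends the theorem of \cite{csyz} from the line to the plane. Since $M(1,\al)$ is bounded in $\al$ by \cite{wid71}, formula (\ref{norm}) also shows that the Widom factors $\|T_n\|_K/\kap(K)^n$ are bounded.

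We have no closed formula for $\ka_n$. It is constructed from the limit functions of the unweighted polynomials. However, it cannot be omitted. The filled Julia set $K$ of $z^2-1/2$ is a closed Jordan domain of capacity one, so that $M(1,1)=1$, whereas by \cite{kambor}, $\|T_{2^j}\|_K=\|T_1\|_K\ge(1+\sqrt3)/2$. The following consequences do not involve $\ka_n$.

\begin{theorem}\label{th2}
Let $K$ consist of $\ell$ disjoint nondegenerate continua.

(i) For every neighborhood of $K$ and all large $n$, at most $\ell-1$ zeros of $T_{n,w}$ lie outside this neighborhood.

(ii) If $\ell=1$, then
$$
\frac{\|wT_{n+1,w}\|_K}{\|wT_{n,w}\|_K}\to\kap(K),\qquad
\frac{T_{n+1,w}}{T_{n,w}}\to\kap(K)\Phi\quad\mbox{locally uniformly in }\C\setminus K.
$$

(iii) If $K$ is the connected filled Julia set of a polynomial of degree at least two, then $T_n/(\kap(K)\Phi)^n\to1$ locally uniformly in $\Om$.
\end{theorem}

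The method also applies to orthogonal polynomials. Let $\varsigma=W\mu+\varsigma_s$ be a finite positive measure on $K$, with $\varsigma_s\perp\mu$ and $\log W\in L^1(\mu)$. Let $D$ be the outer function with $|D^*|^2=W\circ\la$, and let
$$
M_2(W,\al):=\min\int W(z)\sum\nolimits_z|F^*(\theta)|^2\,d\mu(z).
$$
The minimum is taken over the analytic $F$ with character $\al$ such that $F(\infty)=1$ and $|DF|^2$ has a harmonic majorant.

\begin{theorem}\label{th3}
Let $K$ be admissible and let $\mu$ be absolutely continuous with respect to length. Then the monic orthogonal polynomials $P_n$ of $\varsigma$ satisfy
$$
\int|P_n|^2d\varsigma=(1+o(1))\,M_2(W,\chi^n)\kap(K)^{2n},\qquad
\frac{P_n}{\kap(K)^n\Phi^n}-F_n\to0
$$
locally uniformly in $\Om$, where $F_n$ is the extremal function for $M_2(W,\chi^n)$.
\end{theorem}

Such formulas were proved by Widom \cite{wid} for finite systems of smooth arcs and curves, and by Peherstorfer and Yuditskii \cite{pehyud} for homogeneous subsets of $\R$.

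Unlike \cite{wid,and16,berw}, we construct no trial polynomials. We pass to the limit in the Cauchy transforms of the dual extremal measures and arrive at a form of Widom's $H^\infty$--$H^1$ duality \cite{wid,wid71}. The rough part of the boundary is treated by means of the singularity of harmonic measures \cite{mak,bcgj}. The idea of testing each extremal sequence against the dual of another one is borrowed from the $H$-convergence of Murat and Tartar \cite{murtar}.

From now on $K$ is admissible and $\kap(K)=1$. We write $a\preceq b$ if $a\le cb$ with an absolute constant $c$. The letter $C$ denotes constants independent of $n$. Further, $d(\cdot,\cdot)$ is the Euclidean distance, $\Delta(z,t)$ is the closed disk with center $z$ and radius $t$, and $m_2$ is area. Length means one-dimensional Hausdorff measure. Convergence of multiplicative functions is locally uniform convergence on the universal cover.

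\section{Green Lines}

Let $\theta_l$ be the labels of the Green lines which run into zeros of $\ga$, and let $h_l$ be the values of $g$ at those zeros. A zero of order $k$ stops at most $k+1$ lines, so that $\sum_lh_l\le2G(\infty)$. The inverse $\psi$ of $\log\Phi$ is univalent in the slit half-cylinder
$$
\Sigma:=\{s+i\theta:\ s>0,\ \theta\in\T\}\setminus\bigcup_l\{s+i\theta_l:\ 0<s\le h_l\},
$$
and $\psi'=1/\ga(\psi)$. The map $\theta\mapsto\psi(s+i\theta)$ covers $\{g=s\}$ up to finitely many points and carries $m$ to the equilibrium measure $\mu_s$ of this level set. For a multiplicative $F$ we write $\hat F:=F\circ\psi$, using the branch continued from infinity along the Green lines.

By the Borel--Cantelli lemma, for almost every $\theta$ each Stolz angle at $i\theta$ lies in $\Sigma$ near its vertex. Hence $\T$ can be exhausted, up to a null set, by disjoint compact sets $E$ for which the Lipschitz Jordan domain
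$$
D_E:=\{s+iy:\ d(y,E)<s<\delta\},\qquad \operatorname{diam}E<\delta=\delta(E),
$$
lies in $\Sigma$, with $\delta$ as small as we please. On $iE$ the harmonic measure of $D_E$ has the same null sets as $m$. Fatou's theorem in $D_E$ shows that $\psi$ has angular limits $\la(\theta)$ almost everywhere. Since $\mu_s\to\mu$ as $s\to0$, the image measure $\la_*m$ equals $\mu$. Moreover,
\begin{equation}\label{ac}
\la_*(m|_E)\ \mbox{ is absolutely continuous with respect to the harmonic measure of }\psi(D_E).
\end{equation}
A subset of zero length of a rectifiable curve has zero harmonic measure in every simply connected domain \cite{bisjon}. With (\ref{ac}), this justifies the remark on rectifiable curves made after Theorem \ref{th1}.

Let $H^p$ be the class of multiplicative analytic $F$ such that $|F|^p$ has a harmonic majorant. Under (\ref{pw}), limits along Green lines can be identified with boundary values on the universal cover, with $m$ corresponding to harmonic measure \cite[Chapters III--VI]{has}. Thus the usual factorization theory applies. We use the following facts.

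(A) For real $\varphi\in L^1(\mu)$ there is an outer function $O$ with $O(\infty)>0$ and $|O^*|=e^{\varphi\circ\la}$. The function $B$ with $|B|=e^{-G}$ lifts to a Blaschke product, and $\hat G$ has angular limit zero almost everywhere. Division by a Blaschke product preserves $H^p$ if the quotient is analytic. A nonzero function of the Smirnov class has nonzero boundary values almost everywhere, and it belongs to $H^1$ if they are integrable.

(B) Every $H^\infty(\al)$ contains a function with $F(\infty)=1$ \cite{wid71}. If $\al_n\to1$, there are $I_n\in H^\infty(\al_n)$ with $|I_n|\le1$ and $I_n(\infty)\to1$. By the theorem of Hayashi and Hasumi, this follows from (\ref{dct}); see \cite{has} and \cite[Theorem 1.2]{csyz}.

(C) If $h$ is single-valued and $Bh/\Phi^k\in H^1$ for some $k\in\Z$, then
\begin{equation}\label{res}
\int h^*dm=\frac1{2\pi i}\oint h\ga\,dz,
\end{equation}
where the integral is taken over a large circle. Indeed, for polynomials this follows from $\la_*m=\mu$, and (\ref{dct}) applies to $h$ minus its principal part at infinity.

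We next split the Green lines into two classes. Call a compact set $E\subset\T$ a \emph{flat piece} if $\psi'$ has a finite nonzero angular limit $a(\theta)$ at $i\theta$, attained in each Stolz angle uniformly for $\theta\in E$, and $\la$ is injective on $E$. Then $a$ is continuous on $E$. Comparing two Stolz angles at a common point, we obtain
\begin{equation}\label{whit}
\la(\theta')-\la(\theta)=(ia(\theta)+o(1))(\theta'-\theta),\qquad \theta,\theta'\in E,
\end{equation}
uniformly as $\theta'-\theta\to0$. In particular, $\la$ is bi-Lipschitz on $E$.

\begin{lemma}\label{lem1}
There is a Borel set $X=X_r\cup X_s\subset\T$ of full measure with the following properties.

(i) $X_r$ is a countable disjoint union of flat pieces. If $\theta\ne\theta'$ in $X_r$ have the same end, then $a(\theta)/a(\theta')<0$. Hence at most two of these lines have a given end.

(ii) $\la$ is injective on $X_s$. The set $S:=\la(X_s)$ has zero length and is disjoint from $\la(X_r)$.

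(iii) Every complex measure on $K$ which annihilates all polynomials is singular to $\mu|_S$.
\end{lemma}

\noindent{\bf Proof.} Let $X_r$ be the set where $\psi'$ has a finite nonzero angular limit, and let $X_s$ be its complement. We remove null sets from both as we proceed. Egorov's theorem and (\ref{whit}), whose proof does not use injectivity, give the decomposition in (i). Near $\la(\theta)$, the images of the Stolz angles at $i\theta$ cover every sector of opening less than $\pi$ bisected by the direction $a(\theta)$. Since $\psi$ is univalent, the rest of (i) follows.

By Makarov's theorem (see \cite{mak} and \cite[Chapter VI]{garmar}), the set where the derivative of a univalent function in the disk has no finite nonzero angular limit contains a subset of full measure whose image has zero length. The Riemann map onto $D_E$ has a finite nonzero angular derivative almost everywhere. Applying the theorem to its composition with $\psi$, we can assume that $S$ has zero length. By (i), the set $X_r\cap\la^{-1}(S)$ is null, and we remove it.

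We now use the argument of \cite{bcgj}. Let $\om_1,\om_2$ be harmonic measures of two disjoint simply connected domains. At a common boundary point $z$, Beurling's inequality gives
$$
\om_1(\Delta(z,t))\,\om_2(\Delta(z,t))=O(t^2),\qquad t\to0
$$
(see \cite[Chapters IV and VI]{garmar}). Therefore, $\om_1(\Delta(z,t))=O(t)$ wherever the derivative $d\om_2/d\om_1$ exists and is positive. On that set $\om_1$ is absolutely continuous with respect to length. Consequently,
\begin{equation}\label{sing}
\om_1|_S\perp\om_2 .
\end{equation}
Let $I,J\subset\T$ be disjoint closed arcs with rational endpoints. Apply (\ref{ac}) and (\ref{sing}) to disjoint domains $\psi(D_E)$ and $\psi(D_{E'})$ with $E\subset I$ and $E'\subset J$. We get $\la_*(m|_{I\cap X_s})\perp\la_*(m|_J)$. Removing one null set for each pair $I,J$ makes $\la$ injective on $X_s$.

Finally, let a measure on $K$ annihilate all polynomials, and sweep its interior part to $\partial K$. By E.~Bishop's form of the F. and M. Riesz theorem \cite{bis}, the resulting measure is absolutely continuous with respect to a weighted sum of the harmonic measures of the interior components of $K$. So is the restriction of the original measure to $\partial K$. These components are simply connected and disjoint from every $\psi(D_E)$. Thus (iii) follows from (\ref{ac}) and (\ref{sing}).
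\eop

By (i) and (ii), $\la$ maps null subsets of $X$ to $\mu$-null sets. The sums $\sum_z$ are taken over $\theta\in X$. There is a function $\om$ on $X$ with $0<\om\le1$, equal to one on $X_s$, such that for Borel $\varphi\ge0$,
\begin{equation}\label{dis}
\int\varphi\,dm=\int\sum\nolimits_z\om(\theta)\varphi(\theta)\,d\mu(z).
\end{equation}
We regard functions on $K$ as functions on $X$ by composing them with $\la$.

The next lemma is of Khinchin--Ostrowski type. Here and below $n$ may run through a subsequence.

\begin{lemma}\label{lem2}
Let $F_n$ and $F$ be multiplicative meromorphic functions with $\hat F_n\to\hat F$ locally uniformly in $\Sigma$. Assume that
\begin{equation}\label{maj}
|B^3F_n|^{1/8}\le H_n\ \mbox{ in }\{g>1/(2n)\},\qquad H_n\mbox{ harmonic},\qquad H_n(\infty)\le C.
\end{equation}
Let $\beta_n$ be probability measures on a fixed compact subset of $\{\Re\tau\ge1\}$, and let
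$$
A_n(\theta):=\int\hat F_n(i\theta+\tau/n)\,d\beta_n(\tau).
$$
Then for $p\ge1/8$, $b\in\C$, and Borel $\varphi\ge0$,
\begin{equation}\label{lsc}
\int|F^*-b|^p\varphi\,dm\le\liminf_{n\to\infty}\int|A_n-b|^p\varphi\,dm .
\end{equation}
If the $A_n$ are bounded in $L^2$ on a set, they converge weakly to $F^*$ on that set. If the $F_n$ are bounded in $H^{1/8}$, both assertions also hold with $A_n:=F_n^*$.
\end{lemma}

\noindent{\bf Proof.} It suffices to prove (\ref{lsc}) with the integrals taken over a set $E$ of our exhaustion. We can assume that the Stolz angles of a fixed large opening and of height $2\delta$ with vertices in $iE$ lie in $\Sigma$, and that $\hat G\le1$ in them. For large $n$ the function
$$
{\cal A}_n(\z):=\int\hat F_n(\z+\tau/n)\,d\beta_n(\tau)
$$
is analytic on $\overline{D_E}$. (For the $\theta$ at which the integral defining $A_n$ has no meaning, we set $A_n:=0$.) Harnack's inequality gives $|{\cal A}_n(\z)|^{1/8}\le C\hat H_n(\z+1/n)$ on $\overline{D_E}$.

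Hence the subharmonic functions $|{\cal A}_n-b|^{1/16}$ are bounded in $L^2$ of the harmonic measure on $\partial D_E$. Let $h$ be a weak limit of their boundary values along a subsequence realizing the lower limit. The Poisson integral of $h$ majorizes $|\hat F-b|^{1/16}$. Thus $F^*$ exists and $|F^*-b|^{1/16}\le h$ almost everywhere on $E$. The convex functional $\int_Eh^{16p}\varphi\,dm$ is weakly lower semicontinuous, which gives (\ref{lsc}). If the $F_n$ are bounded in $H^{1/8}$, the same argument applies to ${\cal A}_n:=\hat F_n$.

For weak convergence, take $p=1$, let $\varphi$ be the indicator of a subset of the given set, and use
$$
0\le|x-b|-|b|+\frac{\Re(x\bar b)}{|b|}\le\frac{|x|^2}{2|b|}.
$$
Letting $b\to\infty$ along every ray in (\ref{lsc}), we obtain $\int A_n\varphi\,dm\to\int F^*\varphi\,dm$.
\eop

Take $p=1$, $b=0$, and $\varphi=\rho\,1_Q/\om$ with $Q\subset K$ in the last assertion of the lemma. By (\ref{dis}), the norm $\|\cdot\|_\rho$ is lower semicontinuous under bounded convergence. Together with (B), this shows that the minimum in (\ref{ext}) is attained.

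\section{Extremal Measures}

In this section we derive Theorems \ref{th1} and \ref{th2} from two lemmas, which are proved in Sections 4 and 5. Let $\nu_n$ be complex measures on $K$ such that
\begin{equation}\label{ann}
\|\nu_n\|\le C,\qquad \int t^j\,d\nu_n(t)=0,\quad 0\le j<n.
\end{equation}
Consider
$$
f_n(z):=\int\frac{d\nu_n(t)}{z-t},\qquad v_n:=\frac{f_n''\,\Phi^n}{n^2\ga^3}.
$$
Since $f_n(z)=O(z^{-n-1})$ at infinity, $B^3v_n$ is analytic in $\Om$.

\begin{lemma}\label{lem3}
The functions $v_n$ satisfy (\ref{maj}). Along a subsequence, $|\nu_n|$ converges weak$^*$ to a measure $\sigma$, and there is a multiplicative function $v$ such that
$$
B^3v_n\to B^3v,\qquad f_n\Phi^n\to v\ga,\qquad Bv\in H^{1/8},\qquad v(\infty)=\lim\int t^nd\nu_n(t).
$$
If $\sigma'$ is the density of the absolutely continuous part of $\sigma$ with respect to $\mu$, then
\begin{equation}\label{rough}
|v^*|\le c_0\sigma'\quad\mbox{a.e. on }X_s,
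\end{equation}
where $c_0\ge2$ is an absolute constant.
\end{lemma}

\begin{lemma}\label{lem4}
In the setting of Lemma \ref{lem3}, we have
\begin{equation}\label{flat}
\om|v^*|\le\sigma'\quad\mbox{a.e. on }X_r,
\end{equation}
as well as $Bv\in H^1$ and $\int|v^*|dm\le c_0\|\sigma\|$. Furthermore, let $k\in\Z$, and let $p_n$ be polynomials of degree at most $n+k$ such that $\|wp_n\|_K\le1$ and $p_n/\Phi^{n+k}\to u$ along the same subsequence. Then
\begin{gather}
w(z)\sum\nolimits_z|u^*(\theta)|\le1\quad\mbox{for $\mu$-a.e. }z,\label{two}\\
w|u^*v^*|\le\sigma'\quad\mbox{a.e. on }X_s.\label{prod}
\end{gather}
\end{lemma}

It is essential that in (\ref{prod}) the polynomials need not be related to the measures.

The functions $U_n:=T_n/(\|T_n\|_K\Phi^n)$ are bounded by one. Let $\cal L$ be the set of their limit functions. It is a compact metric space.

\begin{lemma}\label{lem5}
Let $U_n\to U$ along a sequence $\Lambda$. Then $U(\infty)>0$, and $\chi^n$ converges along $\Lambda$ to the character $\al$ of $U$. The function $\ka_U$ defined by
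$$
\ka_U(\la(\theta)):=1/|U^*(\theta)|,\quad\theta\in X_s;\qquad \ka_U:=1\ \mbox{ on }K\setminus S,
$$
satisfies $1\le\ka_U\le c_0$ almost everywhere. For every $w$ and every $k\in\Z$, the problem $M(w\ka_U,\al\chi^k)$ has a unique extremal function $F$, and along $\Lambda$,
$$
\|wT_{n+k,w}\|_K\to M(w\ka_U,\al\chi^k),\qquad T_{n+k,w}/\Phi^{n+k}\to F.
$$
Moreover, $w\ka_U|F^*|=M(w\ka_U,\al\chi^k)$ almost everywhere on $X_s$.
\end{lemma}

\noindent{\bf Proof.} We are free to pass to subsequences of $\Lambda$. Let $t_n:=\|wT_{n,w}\|_K$. By the Hahn--Banach theorem, there are measures $\nu_n$ satisfying (\ref{ann}) such that
$$
\int\frac{d|\nu_n|}{w}=1,\qquad\int t^n\,d\nu_n(t)=t_n .
$$
Apply Lemma \ref{lem3} to the measures $\nu_{n+k}$, $n\in\Lambda$, and assume also that $T_{n+k,w}/(t_{n+k}\Phi^{n+k})\to u$. Then $uv$ is single-valued and $u(\infty)v(\infty)=1$. In particular, $u^*$ and $v^*$ are nonzero almost everywhere. We use (\ref{dct}) and (\ref{dis}), then (\ref{prod}) on $S$ and (\ref{flat}), (\ref{two}) off $S$:
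$$
1=\int u^*v^*dm\le\int\sum\nolimits_z\om|u^*v^*|\,d\mu\le\int\frac{\sigma'}w\,d\mu\le1 .
$$
Therefore,
\begin{equation}\label{eq}
u^*v^*\ge0\ \mbox{ a.e.},\qquad \sum\nolimits_z\om u^*v^*=\frac{\sigma'}{w}\ \ \mu\mbox{-a.e.},\qquad\int\frac{\sigma'}{w}\,d\mu=1.
\end{equation}

For $w=1$ and $k=0$ we have $u=U$. Denote the corresponding $v$ and $\sigma'$ by $V$ and $\sigma_0'$. We see that $U(\infty)>0$, so that the characters converge. On $X_s$ we have $\sigma_0'=|U^*V^*|$, and (\ref{rough}) gives $1/c_0\le|U^*|\le1$.

Now let $w$ and $k$ be arbitrary. Apply (\ref{prod}) to the polynomials of each of the two problems and the measures of the other. By (\ref{eq}), almost everywhere on $X_s$,
$$
w|u^*V^*|\le\sigma_0'=|U^*V^*|,\qquad |U^*v^*|\le\sigma'=w|u^*v^*|.
$$
Hence $w\ka_U|u^*|=1$ on $X_s$. Together with (\ref{two}), this gives $\|u\|_{w\ka_U}\le1$.

Let $Y\in H^\infty(\al\chi^k)$ and $\|Y\|_{w\ka_U}\le1$. On $X_s$ we have $|Y^*|\le|u^*|$, and on $X_r$ we have (\ref{flat}). Thus $\sum_z\om|Y^*v^*|\le\sigma'/w$, and (\ref{dct}) yields
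$$
|Y(\infty)|\,v(\infty)=\Big|\int Y^*v^*dm\Big|\le1 .
$$
It follows that $M(w\ka_U,\al\chi^k)=v(\infty)=\lim t_{n+k}$ and that $u/u(\infty)$ is extremal.

If $Y(\infty)=u(\infty)$, equality forces $\sum_z\om Y^*v^*=\sigma'/w=\sum_z\om u^*v^*$. By (\ref{dis}) and (\ref{res}),
$$
\oint z^j(Y-u)v\ga\,dz=0,\qquad j\ge0.
$$
Since $(Y-u)v\ga$ vanishes at infinity, it vanishes identically, and $Y=u$. This proves uniqueness, and with it convergence along the whole of $\Lambda$.
\eop

\noindent{\bf Proof of Theorem \ref{th1}.} First, we claim that $U\mapsto\log\ka_U$ is weak$^*$ continuous on $\cal L$. Let $U^j\to U$ in $\cal L$. Let $V^j$ be associated with $U^j$ as in the last proof, and let $O^j$ be the outer function with boundary modulus $\ka_{U^j}$. By Lemma \ref{lem4}, the $BV^j$ are bounded in $H^1$. Passing to a subsequence, we assume that $BV^j\to BV\in H^1$ and that $\log\ka_{U^j}\to\log\ka$ weak$^*$. Then $O^j\to O$, the outer function with boundary modulus $\ka$.

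Since $|U^jO^j|\le1$, we have $\ka|U^*|\le1$. On $X_s$ the boundary moduli of $V^j/O^j$ and $U^jV^j$ agree. Hence Lemma \ref{lem2}, (\ref{eq}), and (\ref{dct}) give
$$
\int_{X_s}\frac{|V^*|}{\ka}\,dm+\int_{X_r}|U^*V^*|\,dm\le\liminf\int|(U^jV^j)^*|\,dm=1=U(\infty)V(\infty)\le\int|U^*V^*|\,dm.
$$
As $V^*\ne0$ almost everywhere, $\ka|U^*|=1$ on $X_s$. Thus $\ka=\ka_U$, which proves the claim.

Choose a point $U^{(n)}\in\cal L$ nearest to $U_n$, and let $\ka_n:=\ka_{U^{(n)}}$, changed on a null set so that $1\le\ka_n\le c_0$ everywhere. It is enough to verify the limit relations along a sequence on which $U_n\to U$. Then $U^{(n)}\to U$, so that $\log\ka_n\to\log\ka_U$ weak$^*$. By Lemma \ref{lem5} with $w=1$ and $k=1$, the functions $U_{n+1}$ converge as well, and their limit has the same modulus as $U$ on $X_s$. Hence $\log\ka_{n+1}\to\log\ka_U$ weak$^*$, and (\ref{kap}) follows.

Let $F$ be the extremal function for $M:=M(w\ka_U,\al)$, and let $M_n:=M(w\ka_n,\chi^n)$. The outer functions $O_n$ with boundary modulus $\ka_U/\ka_n$ tend to $1$, and so do their characters. By (B), there are $I_n$ with $|I_n|\le1$ and $I_n(\infty)\to1$ such that $FO_nI_n\in H^\infty(\chi^n)$. Since $\|FO_nI_n\|_{w\ka_n}\le M$, we get $\limsup M_n\le M$.

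On the other hand, $\|F_n/O_n\|_{w\ka_U}=M_n$, and every limit function of $F_n/O_n$ is a competitor for $M$. By lower semicontinuity and uniqueness, $M_n\to M$ and $F_n\to F$. Now (\ref{norm}) and (\ref{strong}) follow from Lemma \ref{lem5}.
\eop

\noindent{\bf Proof of Theorem \ref{th2}.} (i) By Hurwitz's theorem, it suffices to show that the function $u$ from the proof of Lemma \ref{lem5} has at most $\ell-1$ zeros. The differential $uv\ga\,dz$ is analytic in $\Om$ except for a simple pole at infinity. It vanishes at the zeros of $u$, because $v\ga$ is analytic.

Map $\Om$ conformally onto a domain bounded by $\ell$ circles. Near the boundary, $uv$ is of class $H^1$ and has real boundary values by (\ref{eq}). Hence it extends by reflection, as does $\ga\,dz=d\log\Phi$. We obtain a differential with two simple poles on the double of $\Om$, which has genus $\ell-1$. Its $2\ell-2$ zeros are placed symmetrically, so at most $\ell-1$ of them lie in $\Om$.

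(ii) All characters are trivial. By Lemma \ref{lem5}, the limits for $k=0$ and $k=1$ coincide, and by the proof of (i) the limit function has no zeros.

(iii) We can assume that the polynomial $P$ is monic. If $d$ is its degree, then $\Phi\circ P=\Phi^d$, and $T_{dn}=T_n\circ P$ by \cite{kambor}. The functions $Y_n:=T_n/\Phi^n$ are uniformly bounded and equal to one at infinity, and $Y_{dn}=Y_n\circ P$. By the Schwarz lemma,
$$
|Y_{d^jn}-1|\le C|\Phi|^{-d^j},
$$
with $C$ independent of $j$ and $n$. By (ii), $Y_{n+k}-Y_n\to0$ for $0\le k<d^j$. Letting first $n$ and then $j$ tend to infinity, we obtain $Y_n\to1$.
\eop

\section{Estimates of Cauchy Transforms}

\noindent{\bf Proof of Lemma \ref{lem3}.} Let $n$ be large and let $s$ be either $1/(4n)$ or $1/n$. On the layer $L_s:=\{s<g<2s\}$ consider the probability measure
$$
\bar\mu_s:=\frac1s\int_s^{2s}\mu_t\,dt,\qquad\mbox{that is,}\qquad d\bar\mu_s=\frac{|\ga|^2}{2\pi s}\,dm_2 .
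$$
For $\z\in L_s$ let
$$
r:=\frac s{|\ga(\z)|},\qquad d_1:=d(\z,K),\qquad d_j:=d(\z,\{g\ge2^js\}),\quad j\ge2,
$$
$$
N(\z):=\sum_{j\ge1}2^j\Big(\frac r{d_j}\Big)^3,\qquad
{\cal M}\nu(\z):=\sup_{t>0}\frac{|\nu|(\Delta(\z,t))}{\bar\mu_s(\Delta(\z,t))}.
$$
The potential $\int\log|z-\xi|\,d\bar\mu_s(\xi)$ is the mean of $\max(g(z),t)$ over $s<t<2s$. For $j\ge2$ it lies between $0$ and $2^js$ in $\Delta(\z,d_j)$. By Jensen's formula, $\bar\mu_s(\Delta(\z,d_j/2))\preceq2^js$. Splitting $K$ by the circles with center $\z$ and radii $d_j/2$, $j\ge2$, we find that every measure $\nu$ on $K$ satisfies
\begin{equation}\label{pt}
\frac{s^2}{|\ga(\z)|^3}\int\frac{d|\nu|(t)}{|\z-t|^3}\preceq\frac{r^3}s\,{\cal M}\nu(\z)\sum_{j\ge1}\frac{2^js}{d_j^3}=N(\z)\,{\cal M}\nu(\z).
\end{equation}
In particular, $|v_n|\preceq N\,{\cal M}\nu_n$ on $L_s$.

Let $\eta$ be either identically one or a smooth compactly supported function with $0\le\eta\le1$. We claim that
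\begin{equation}\label{N}
\limsup_{s\to0}\int\eta^2N^{1/6}d\bar\mu_s\preceq\int\eta^2d\mu .
\end{equation}
Let $j\ge2$ and $t:=2^js$. By the maximum principle, the components of $\{g<t\}$ are simply connected. Hence Ancona's form of Hardy's inequality \cite{anc},
$$
\int_{\{g<t\}}\frac{\varphi(\z)^2}{d(\z,\{g\ge t\})^2}\,dm_2(\z)\le16\int_{\{g<t\}}|\nabla\varphi|^2dm_2,
$$
holds for Lipschitz functions $\varphi$ vanishing on $\{g=t\}$. Take $\varphi=\eta\min(t-g,t/2)$, which equals $\eta t/2$ on $L_s$. Since $|\nabla g|=|\ga|$, we obtain
$$
\int\eta^2\Big(\frac r{d_j}\Big)^2d\bar\mu_s=\frac s{2\pi}\int_{L_s}\frac{\eta^2}{d_j^2}\,dm_2
\preceq2^{-j}\int\eta^2d\bar\mu_{t/2}+s\int|\nabla\eta|^2dm_2 .
$$
By H\"older's inequality, for fixed $j$,
$$
\limsup_{s\to0}\ 2^{j/6}\int\eta^2\Big(\frac r{d_j}\Big)^{1/2}d\bar\mu_s\preceq2^{-j/12}\int\eta^2d\mu .
$$
The case $\eta\equiv1$ shows that the expression under the upper limit is $\preceq2^{-j/12}$ for all $s$. So we may sum over $j\ge2$.

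It remains to treat $j=1$. Let $n(s)$ be the number of slits with $h_l\ge s/2$. Since $\sum h_l<\infty$, we have $s\,n(s)\to0$. Let $\z=\psi(\tau)\in L_s$ and $x\ge8$. If $\Im\tau$ is at distance at least $4s/x$ from the corresponding $\theta_l$, then $\psi$ is univalent in the disk of radius $4s/x$ about $\tau$. Koebe's one-quarter theorem then gives $d_1\ge r/x$. Therefore,
$$
\bar\mu_s\{r/d_1>x\}\preceq\frac{s\,n(s)}x,\qquad x\ge8,
$$
and $\int\eta^2(r/d_1)^{1/2}d\bar\mu_s\le\sqrt8\int\eta^2d\mu+o(1)$. This proves (\ref{N}).

By the Besicovitch covering theorem, $\bar\mu_s\{{\cal M}\nu>x\}\preceq\|\nu\|/x$. Consequently,
$$
\int\eta^2({\cal M}\nu)^{1/2}d\bar\mu_s\preceq\Big(\|\nu\|\int\eta^2d\bar\mu_s\Big)^{1/2}.
$$
Together with (\ref{N}) and H\"older's inequality with exponents $4$ and $4/3$, this yields
\begin{equation}\label{key}
\int\eta^2(N{\cal M}\nu)^{1/8}d\bar\mu_s\preceq\|\nu\|^{1/8}\Big(\int\eta^2d\mu+o(1)\Big)^{7/8},
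\end{equation}
where the term $o(1)$ does not depend on $\nu$.

Take $\eta\equiv1$ and $s=1/(4n)$. By (\ref{pt}) and (\ref{key}), there is a level $t<1/(2n)$ with $\int|v_n|^{1/8}d\mu_t\le C$. The function $|B^3v_n|^{1/8}$ is subharmonic in $\Om$, so its Poisson integral in $\{g>t\}$ gives (\ref{maj}). By Harnack's inequality and Montel's theorem, $B^3v_n\to B^3v\in H^{1/8}$ along a subsequence. The value $v(\infty)$ is as stated, because
$$
v_n(\infty)=\frac{(n+1)(n+2)}{n^2}\int t^nd\nu_n(t).
$$

Next, $|f_n''(\z)|\le Cn^2(1+|\z|)^{-3}e^{-ng(\z)}$ on compact subsets of $\Om$. A finite point $z\in\Om$ with $\ga(z)\ne0$ can be joined to infinity by a path, ending in a ray, on which $g\ge g(z)+\varepsilon\min(t,1)$. Here $t$ is the arc length, and the paths and $\varepsilon>0$ can be chosen locally uniformly in $z$. The formula
$$
f_n(z)=\int_z^\infty(\z-z)f_n''(\z)\,d\z
$$
shows that $y_n:=f_n\Phi^n$ is locally bounded near such points. By the maximum principle it is locally bounded in $\Om$. Since
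$$
\ga^3v_n=\ga^2y_n-\frac{2\ga y_n'+\ga'y_n}n+\frac{y_n''}{n^2},
$$
we have $y_n\to v\ga$. Thus $Bv$ is analytic, and $Bv\in H^{1/8}$ by (A).

To prove (\ref{rough}), take $s=1/n$. Let $Q\subset S$ be compact, let $Q'$ be a compact neighborhood of $Q$, and let $\eta$ equal one near $Q$ and be supported in the interior of $Q'$. On the support of $\eta$, (\ref{pt}) gives
$$
|v_n|\preceq N\,{\cal M}(\nu_n|_{Q'})+C\,r^3/s .
$$
The last term is negligible, since $\int(r^3/s)^{2/3}d\bar\mu_s=s^{1/3}m_2(L_s)/(2\pi)\to0$. By (\ref{key}), there are $\tau_n\in(1,2)$ such that
$$
\limsup_{n\to\infty}\int\eta^2|v_n|^{1/8}d\mu_{\tau_n/n}\preceq\sigma(Q')^{1/8}\mu(Q')^{7/8}.
$$
If $\la(\theta)\in Q$, then $\eta(\psi(i\theta+\tau_n/n))=1$ for all large $n$. Apply Lemma \ref{lem2}, with $\beta_n$ the unit mass at $\tau_n$, on the sets where this holds from a fixed index on. Letting $Q'$ shrink to $Q$, we obtain
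$$
\int_{\la^{-1}(Q)}|v^*|^{1/8}dm\preceq\sigma(Q)^{1/8}\mu(Q)^{7/8}.
$$
Recall that $\la$ identifies $(X_s,m)$ with $(S,\mu)$. Suppose that $|v^*|\ge x$ and $\sigma'\le y$ on a subset of $S$ of positive measure. Choosing $Q$ of positive measure in this subset, free of the singular part of $\sigma$, we get $x\preceq y$. This proves (\ref{rough}).
\eop

\section{Boundary Values}

\noindent{\bf Proof of Lemma \ref{lem4}.} We begin with (\ref{flat}). Let $E$ be a flat piece and let $\beta$ be a compactly supported probability measure on the line $\Re\tau=1$. The averages of $v_n$ from Lemma \ref{lem2} are
\begin{equation}\label{ker}
\begin{gathered}
A_n(\theta)=ne^{in\theta}\int q_n(\theta,t)\,d\nu_n(t),\\
q_n(\theta,t):=2\int e^\tau\left(\frac{\psi'(i\theta+\tau/n)}{n(\psi(i\theta+\tau/n)-t)}\right)^3d\beta(\tau).
\end{gathered}
\end{equation}
The functions $n(\psi(i\theta+\tau/n)-\la(\theta))/a(\theta)$ tend to $\tau$, locally uniformly in $\Re\tau>0$ and uniformly in $\theta\in E$. By Rouch\'e's theorem, for large $n$ the points
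$$
x:=n(t-\la(\theta))/a(\theta),\qquad t\in K,\ \theta\in E,
$$
avoid any given compact subset of the right half-plane. Therefore, uniformly for $t\in K$ and $\theta\in E$,
\begin{equation}\label{ker2}
|q_n(\theta,t)|\le\frac C{(1+|x|)^3},\qquad q_n(\theta,t)=q(x)+o(1),\qquad q(x):=2\int\frac{e^\tau d\beta(\tau)}{(\tau-x)^3}.
\end{equation}
Let $J_n(t):=n\int_E|q_n(\theta,t)|\,dm(\theta)$. Given $t\in K$, choose $\theta_0\in E$ with $\la(\theta_0)$ nearest to $t$, and write $\theta=\theta_0+y/n$. Since $\la$ is bi-Lipschitz on $E$, we have $|y|+n\,d(t,\la(E))\le C|x|$. Hence
\begin{equation}\label{J}
J_n(t)\le C\big(1+n\,d(t,\la(E))\big)^{-2}.
\end{equation}
If $t=t_n$ and $n\,d(t_n,\la(E))$ stays bounded, then by (\ref{whit}), along a subsequence, $x=x_0-iy+o(1)$ locally uniformly in $y$, with $\Re x_0\le0$. It follows that
\begin{equation}\label{J2}
\limsup_{n\to\infty}\|J_n\|_K\le\sup_{\xi\le0}\frac1{2\pi}\int_\R|q(\xi+iy)|\,dy .
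\end{equation}

Now let $\beta$ be the uniform distribution on $[1-iR,1+iR]$, with density $\beta_R(\Im\tau)$. Then
$$
q(\xi+iy)=e^{iy}\int_\R\beta_R(y+t)\,\phi(t)\,dt,\qquad\phi(t):=\frac{2e^{1+it}}{(1-\xi+it)^3}.
$$
For $\xi\le0$, the residue theorem gives $\int\phi=2\pi e^\xi\le2\pi$. Also $\int|t\phi(t)|\,dt\le4e$ and $\|\beta_R(\cdot+t)-\beta_R\|_{L^1}\le|t|/R$. Thus the right-hand side of (\ref{J2}) is at most $1+2/R$. By Lemma \ref{lem2} and (\ref{J}),
$$
\int_E|v^*|\,dm\le\liminf\int J_n\,d|\nu_n|\le(1+2/R)\,\sigma(\la(E)).
$$
Let $R\to\infty$. Every compact subset of a flat piece is a flat piece, so (\ref{flat}) follows from (\ref{dis}). By (\ref{rough}) and (\ref{flat}), $\int|v^*|dm\le c_0\|\sigma\|$, and then $Bv\in H^1$ by (A).

Next, we prove (\ref{two}). Extend $w$ continuously to $\overline\C$ so that $\log w$ is harmonic in $\Om$. By the maximum principle,
\begin{equation}\label{bw}
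w|p_n|\le e^{(n+k)g}\quad\mbox{in }\C.
\end{equation}
This gives (\ref{two}) at the points which are the end of only one line.

Let $z=\la(\theta)=\la(\theta')$ with $\theta\ne\theta'$ in $X_r$. Put $a:=a(\theta)$ and $b:=-a/a(\theta')>0$. Then
$$
n\,g(z+ax/n)\to\max(\Re x,-b\Re x),\qquad\Re x\ne0.
$$
For small $|x|$ we have $g(z+ax)\le C|x|$ in the sectors $|\arg(\pm x)|\le\pi/3$. The same bound holds in the two remaining sectors, by comparison of the subharmonic function $g(z+ax)$ with a multiple of $|\Im x|$. By (\ref{bw}), the functions $w(z)p_n(z+ax/n)e^{(b-1)x/2}$ of the variable $x$ form a normal family. Each limit function $h$ is entire and satisfies
$$
|h(x)|\le e^{c|\Re x|},\qquad c:=(1+b)/2.
$$
For $|\epsilon|=1$, the function $\frac12\big(\epsilon h(x)+\overline{\epsilon h(-\bar x)}\big)$ has exponential type at most $c$, and it is real and bounded by one on the imaginary axis. By the Duffin--Schaeffer inequality \cite{dufsch}, its modulus is at most $\cosh(c\Re x)$. A suitable choice of $\epsilon$ gives
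$$
e^{-ct}\big(|h(t)|+|h(-t)|\big)\le1+e^{-2ct},\qquad t>0.
$$
Let $u_n:=p_n/\Phi^{n+k}$ and take $t=R/|a|$. The last inequality means that
\begin{equation}\label{ds}
\limsup_{n\to\infty}\ w(z)\sum\nolimits_z\Big|\hat u_n\Big(i\theta+\frac{R}{n|a(\theta)|}\Big)\Big|\le1+e^{-R/|a|}.
\end{equation}

Let $Q$ be a Borel set of such points $z$ on which both values $|a(\theta)|$ are bounded. In (\ref{ds}), replace $R/|a(\theta)|$ by the next integer $j(\theta)$. The $u_n$ are uniformly bounded, so by Cauchy's estimate this changes the left-hand side by $O(1/R)$. Apply Lemma \ref{lem2} on each set $\{j(\theta)=j\}$, with $\beta_n$ the unit mass at $j$ and $\varphi=w1_Q/\om$, and sum over $j$. By (\ref{dis}) and Fatou's lemma,
$$
\int_Qw\sum\nolimits_z|u^*|\,d\mu\le(1+O(1/R))\,\mu(Q).
$$
Letting $R\to\infty$, we obtain (\ref{two}).

Finally, we prove (\ref{prod}). Let $\nu$ be a weak$^*$ limit point of the measures $p_n\nu_n$. Then $|\nu|\le\sigma/w$. The function $h:=uv\Phi^k=\lim p_nf_n/\ga$ is single-valued, and $Bh/\Phi^k\in H^1$. By (\ref{res}), for every polynomial $p$,
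$$
\int p\,d\nu=\lim\frac1{2\pi i}\oint p\,p_nf_n\,dz=\frac1{2\pi i}\oint p\,h\ga\,dz=\int p(\la)\,h^*dm .
$$
Thus $\nu-\la_*(h^*m)$ annihilates all polynomials. By Lemma \ref{lem1}(iii), it is singular to $\mu|_S$. By Lemma \ref{lem1}(ii), the density of $\nu$ with respect to $\mu$ at $\la(\theta)$ is therefore $h^*(\theta)$ for almost every $\theta\in X_s$. Since $|h^*|=|u^*v^*|$, this yields (\ref{prod}).
\eop

\section{Orthogonal Polynomials}

\noindent{\bf Proof of Theorem \ref{th3}.} In this case $m(X_s)=\mu(S)=0$. By (\ref{dis}), the functional in the definition of $M_2$ is $\langle F,F\rangle$, where
$$
\langle F,Y\rangle:=\int F^*\,\overline{Y^*}\,\frac W\om\,dm .
$$
The minimum exists by (B) and Lemma \ref{lem2}, and the minimizer is unique by strict convexity.

Let $p_n:=P_n/\|P_n\|_{L^2(\varsigma)}$ and $u_n:=p_n/\Phi^n$. The measures $\nu_n:=\bar p_n\varsigma$ satisfy (\ref{ann}), and $\int t^nd\nu_n=\|P_n\|_{L^2(\varsigma)}$. The functions $Du_n$ are bounded in $H^2$, and $\langle u_n,u_n\rangle\le2$. Any sequence of degrees has a subsequence along which Lemma \ref{lem3} applies, $u_n\to u$, and $\chi^n\to\al$. Then $u(\infty)v(\infty)=1$. By Lemma \ref{lem2}, $\langle u,u\rangle\le2$ and $D^*u_n^*\to D^*u^*$ weakly in $L^2(m)$. We claim that
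\begin{equation}\label{refl}
v^*=\overline{u^*}\,W/\om\quad\mbox{a.e.}
\end{equation}

For a finite measure $\varsigma$, we have $\varsigma(\Delta(z,t))=O(t)$ outside a set of $z$ of zero length. Hence we can exhaust $X_r$ by flat pieces $E$ such that $W$ and $1/\om$ are bounded on $E$, $\varsigma_s(\la(E))=0$, and $\varsigma(\Delta(z,t))\le Ct$ for $z\in\la(E)$. Use (\ref{ker}) with $\beta$ the unit mass at $\tau=1$. By (\ref{ker2}), $n\int|q_n(\theta,t)|\,d\varsigma(t)\le C$ for $\theta\in E$. The Cauchy--Schwarz inequality and (\ref{J}) give
$$
\int_E|A_n|^2dm\le C\int J_n|p_n|^2d\varsigma\le C.
$$
By Lemma \ref{lem2},
$$
\int_Ev^*dm=\lim\int_EA_n\,dm=\lim\int Z_n\,\bar p_n\,d\varsigma,\qquad Z_n(t):=n\int_Ee^{in\theta}q_n(\theta,t)\,dm(\theta).
$$
By (\ref{J}), the $Z_n$ are uniformly bounded on $K$ and tend to zero off $\la(E)$. If $\theta$ is a density point of $E$, then (\ref{whit}) and (\ref{ker2}) give
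$$
e^{-in\theta}Z_n(\la(\theta))\to\frac1{2\pi}\int_\R\frac{2e^{1+iy}}{(1+iy)^3}\,dy=1 .
$$
By dominated convergence, both relations also hold in $L^2(\varsigma)$. Since $u_n^*(\theta)=p_n(\la(\theta))e^{-in\theta}$, we obtain
$$
\int_Ev^*dm=\lim\int_E\overline{u_n^*}\,\frac W\om\,dm=\int_E\overline{u^*}\,\frac W\om\,dm .
$$
This holds for all compact subsets of $E$ as well, which proves (\ref{refl}).

Let $F$ be a competitor for $M_2(W,\al)$ with $\langle F,F\rangle<\infty$. The function $BFv$ belongs to the Smirnov class, and its boundary values are integrable by (\ref{refl}). Hence it belongs to $H^1$, and (\ref{dct}) gives $\langle F,u\rangle=v(\infty)$. For $F=u/u(\infty)$ this shows that $\langle u,u\rangle=1$. By the Cauchy--Schwarz inequality, $u/u(\infty)=\lim P_n/\Phi^n$ is the extremal function, and
$$
M_2(W,\al)=v(\infty)^2=\lim\|P_n\|^2_{L^2(\varsigma)}.
$$
Multiplying $u$ by the functions $I_n$ from (B), we get $\limsup M_2(W,\chi^n)\le M_2(W,\al)$. By Lemma \ref{lem2} and uniqueness, $M_2(W,\chi^n)\to M_2(W,\al)$ and $F_n\to u/u(\infty)$. Since every sequence of degrees contains such a subsequence, the theorem follows.
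\eop

\end{document}
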